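\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[parfill]{parskip}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}\newcommand{\cG}{\mathcal G}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Det}{Det}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\res}{res}\DeclareMathOperator{\ver}{ver}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\tr}{tr}

\newtheorem{mthm}{Theorem}\renewcommand{\themthm}{\Roman{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{sett}{Setting}\renewcommand{\thesett}{\Alph{sett}}
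\renewcommand{\qedsymbol}{$\blacksquare$}
\numberwithin{equation}{section}

\title{From the Rubin--Stark conjecture to the Main Conjecture\\ in non-commutative Iwasawa theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p$ be an odd prime. We show that the Rubin--Stark conjecture implies, up to $p$-th roots of unity, the non-commutative Main Conjecture of Mej\'ias Gil and the $p$-part of the equivariant Tamagawa Number Conjecture at $s=0$ for all Galois extensions of number fields. There is no ambiguity for abelian extensions or for unramified ones. We also prove that each of the two conjectures is equivalent to its special case for groups with an abelian normal subgroup of index dividing $p$. No hypothesis on $\mu$-invariants, trivial zeros or signatures is needed. The main tool is an unconditional induction theorem for $p$-integral class functions on the absolute Galois group of $\Q$.
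\end{abstract}

\section*{Introduction}

The integral refinements of Stark's conjecture form a hierarchy. Near its bottom lies the Rubin--Stark conjecture \cite{Rub96}. It concerns abelian extensions only, and says that certain elements built from derivatives of $L$-functions have no denominators. At the top lie the equivariant Tamagawa Number Conjecture (eTNC) of Burns and Flach \cite{BF01} and its Iwasawa-theoretic counterpart. The latter is due to Burns, Kurihara and Sano \cite{BKS17} in the abelian case. Mej\'ias Gil \cite{MG22} formulated it for every Galois extension $L_\infty/K$ which is finite over the cyclotomic $\Z_p$-extension $K_\infty$ of a number field $K$ (see also \cite{BS22}).

To pass from abelian to non-abelian extensions, one has to prove congruences between $L$-functions attached to different base fields. Ritter and Weiss \cite{RW11} and Kakde \cite{Kak13} obtained these from Hilbert Eisenstein series, and so proved the Main Conjecture for totally real fields when $\mu=0$. Johnston and Nickel \cite{JN} removed that hypothesis for groups with abelian Sylow $p$-subgroups. In the framework of \cite{MG22}, all of this concerns totally odd characters. For the other characters the conjecture involves derivatives and regulators. To our knowledge, no general method for proving the congruences was available there, even if every abelian conjecture is granted.

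The aim of this work is to show that, up to $p$-th roots of unity, these congruences are automatic. Throughout, $p$ is odd, and eTNC means the $p$-part of that conjecture for $h^0(\operatorname{Spec}L)$ at $s=0$. Let $\cG=\Gal(L_\infty/K)$. The Interpolation Conjecture of \cite{MG22} predicts series quotients $F_\chi$ which interpolate regulated leading coefficients. The equivariant Main Conjecture (eMC) further predicts a $\zeta\in K_1(\cQ(\cG))$ with reduced norms $\psi_\chi(\zeta)=F_\chi$ and boundary $\partial(\zeta)=\mathfrak c$. Here $\mathfrak c=-\chi_{\Lambda(\cG),\cQ(\cG)}(\mathcal C^\bullet_{S,T},t^\alpha)$ is given by the refined Euler characteristic of an arithmetic complex.

\begin{mthm}\label{A}
Assume the $p$-part of the Rubin--Stark conjecture for all abelian extensions of number fields. Then the eTNC and the eMC hold for all abelian extensions.
\end{mthm}

\begin{mthm}\label{B}
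Assume the eMC for all abelian extensions, and let $L_\infty/K$ be arbitrary.
\begin{enumerate}[i)]
\item The Interpolation Conjecture holds, and some $\zeta'\in K_1(\cQ(\cG))$ satisfies $\partial(\zeta')=p\,\mathfrak c$ and $\psi_\chi(\zeta')=F_\chi^p$ for all $\chi$.
\item If $\cG$ is $p$-elementary, some $\zeta$ satisfies $\partial(\zeta)=\mathfrak c$ and $\psi_\chi(\zeta)/F_\chi\in\mu_p$ for all $\chi$.
\item The eMC holds if no ramification index of $L_\infty/K_\infty$ is divisible by $p$.
\item If the eMC holds for all extensions whose group has an abelian normal subgroup of index $p$, then it holds for $L_\infty/K$.
\end{enumerate}
\end{mthm}

The eMC is known to reduce to the $p$-elementary groups of part ii) \cite[\S3.3.3]{MG22}. On finite level we have the following analogue.

\begin{mthm}\label{C}
Assume the eTNC for all abelian extensions, and let $L/K$ be any Galois extension of number fields.
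\begin{enumerate}[i)]
\item The obstruction to the eTNC for $L/K$ is killed by $p$.
\item The eTNC holds if no ramification index of $L/K$ is divisible by $p$, and also if all characters of $\Gal(L/K)$ are rational, as for symmetric groups.
\item If the eTNC holds for all extensions whose group has an abelian normal subgroup of index $p$, then it holds for $L/K$.
\end{enumerate}
\end{mthm}

By theorem \ref{A}, the Rubin--Stark conjecture implies all of these conclusions, and hence the strong Stark conjecture away from $2$. Burns \cite{Bur07} deduced it from the abelian eTNC, so these two conjectures are equivalent at odd primes.

For a finite group, the congruences in question do not follow from the integrality of the abelian data. For $G_\Q$ the discrepancy turns out to come from the decomposition groups, and so it is visible in totally real fields. This is the content of our main tool.

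\begin{mthm}\label{D}
Let $f\colon G_\Q\to\Z_p$ be a class function which factors through a finite extension unramified outside a finite set of primes $S$. There is a $\Z_p$-valued class function $f^+$, factoring through a finite totally real extension, with the following property. For every Dirichlet character $\varepsilon$ which is trivial on the decomposition groups above $S$, the function $f-\varepsilon f^+$ is a finite sum of functions $\ind_U^{G_\Q}\varphi$ with $U$ open and $\varphi\colon U^{ab}\to\Z_p[\varepsilon]$ locally constant.
\end{mthm}

Several ingredients come from elsewhere. The integral logarithm is due to Oliver and Taylor. The congruences of \S\ref{s:burn} are the M\"obius--Wall congruences of Ritter and Weiss, written in terms of a Burnside ring in the manner of Boltje \cite{Bol98}, and \S\ref{s:eis} adapts the argument of \cite{RW10}. The use of auxiliary tame extensions to turn zero-divisors into regular elements is due to Bullach, Burns, Daoud and Seo \cite{BBDS} (see also \cite{DKS}); we combine it with patching as in \cite{TW95}. The authors of \cite{BBDS} also propose to derive the abelian eTNC from the Rubin--Stark conjecture. In that direction, Bullach and Burns \cite[\S10]{BB25} study the abelian Main Conjecture for $p>3$, away from the trivial and Teichm\"uller characters. Their hypothesis is weaker than ours, since we use Rubin's conjecture with finite split places as well.

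Section 0 translates both conjectures into statements about a single function on the characters of $G_\Q$. Section 1 proves theorem \ref{D}, and section 2 contains the necessary algebra. Section 3 treats totally odd characters. Theorems \ref{B} and \ref{C} are proved in section 4, and theorem \ref{A} in section 5.

We prove no new case of the Rubin--Stark conjecture itself, and we do not know how to remove the $p$-th roots of unity in general. The prime $2$ and the uniqueness of $\zeta$ are not considered.

\setcounter{section}{-1}
\section{Notation, conventions and preliminaries}

We fix an isomorphism $\beta\colon\C_p\cong\C$ and omit it from the notation. Furthermore:
\begin{itemize}
\item $G=G_\Q$. For a finite place $w$ of $\Q^c$, the inertia and decomposition groups are $I_w\subseteq G_w$, and $\deg\colon G_w\to\widehat\Z$ is the unramified quotient. The Teichm\"uller character is $\omega$.
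\item $g=g_pg_{p'}$ is the decomposition of an element of a profinite group into its $p$-part and prime-to-$p$ part. The transfer is $\ver$.
\item For a profinite group $H$, we write $\Lambda(H)=\Z_p[[H]]$, and $R(H)$ for the group of virtual $\Q_p^c$-valued characters with open kernel.
\item $\cO$ is the ring of integers of a finite unramified extension of $\Q_p$.
\item In an expression $C\times P$, the group $C$ is abelian of order prime to $p$ and $P$ is a finite $p$-group.
\end{itemize}

\subsection{Determinants and logarithms}

A square matrix $x$ over $\cO[[H]]$ defines a function $\Det(x)\colon\chi\mapsto\det\rho_\chi(x)$ on characters. Let $\Det(H)=\Det(\Lambda(H)^\times)$. This compact group is the inverse limit of the groups $\Det(H/N)$ over open normal $N$. For a homomorphism $u\colon R(H)\to\C_p^\times$ and $U$ open in $H$, put $\res_Uu=u\circ\ind_U^H$. This operation maps $\Det(H)$ into $\Det(U)$.

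\begin{defn}
We call $u$ \textbf{abelian-integral} if for every open $U$ there is a $u_U\in\Lambda(U^{ab})^\times$ with $\chi(u_U)=u(\ind_U^H\chi)$ for all linear characters $\chi$ of $U$.
\end{defn}

By Brauer's theorem, such a $u$ is $G_{\Q_p}$-equivariant and its values are units. For finite $H$, the same formula defines $u_U\in\C_p[U^{ab}]$ for any $u$, and also defines $\Det(x)_U$ for any matrix $x$. We use the following facts about a finite group $H$.

\begin{enumerate}[(D1)]
\item For $x\in\cO[H]^\times$, let $\log x$ be the linear combination of conjugacy classes on which each character $\chi$ takes the value $\log\Det(x)(\chi)$. Let $\Phi(ag)=\mathrm{Frob}(a)g^p$. Then $\Log x=(1-\Phi/p)\log x$ has coefficients in $\cO$ \cite[theorem 6.2]{Oli88}.
\item If $H$ is a $p$-group, the image of $\Log$ consists of the $\cO$-combinations $\sum a_gg$ of classes with $\prod g^{\tr a_g}=1$ in $H^{ab}$ \cite[theorem 6.6]{Oli88}. If $H$ is an abelian $p$-group, the torsion of $\cO[H]^\times$ is $\mu(\cO)\times H$ \cite[theorem 7.3]{Oli88}.
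\item A $G_{\Q_p}$-equivariant element of $\Det(\cO[H]^\times)$ lies in $\Det(H)$ \cite[chapter 8]{Tay84}.
\item The kernel of reduction modulo $p$ on $R(H)$ is generated by elements $\ind_U^H(\chi-\chi')$ with $\chi,\chi'$ linear and congruent \cite[proposition 1.8]{Del73}.
\item For $x\in H$ of order prime to $p$, let $P_x$ be a Sylow $p$-subgroup of its centraliser, and let $b_x$ be induced from the indicator function of $xP_x$ in $\langle x\rangle\times P_x$. Then $b_x(g)$ is a $p$-adic unit if $g_{p'}$ is conjugate to $x$, and is zero otherwise \cite[chapter 10]{Ser77}.
\end{enumerate}
Some sequence of powers of $\sum_xb_x$ tends to $1$. Expanding these powers by Mackey's formula and applying a $\Z_p$-linear retraction $\cO\to\Z_p$, we obtain an identity
\begin{equation}\label{brauer}
1=\sum_ic_i\ind_{E_i}^H\theta_i\qquad\text{in }\Z_p\otimes R(H),
\end{equation}
where $c_i\in\Z_p$, $E_i=C_i\times P_i$, and $\theta_i$ is a character of $C_i$.

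\subsection{The conjectures as functions on characters}

Let $L/K$ be a Galois extension of number fields with group $H$, and let $S$ contain the archimedean and ramified places. Let $Y_S(L)$ be the free $\Z_p$-module on the places above $S$, and $X_S(L)$ the submodule of degree zero. There is a canonical perfect complex $\mathcal C_{L,S}$ over $\Z_p[H]$. Its $H^0$ is $\Z_p\otimes\cO_{L,S}^\times$, and its $H^1$ is an extension of $X_S(L)$ by the $p$-part of the $S$-class group. Trivialised by the Dirichlet regulator, it defines a class in $\Hom(R(H),\C_p^\times)/\Det(H)$. We normalise this so that a matrix $A$, viewed as a complex in degrees $0$ and $1$ with finite cohomology, has class $\Det(A)$.

Let $\Omega(L/K)$ be the function $\chi\mapsto L_S^*(\check\chi,0)$ divided by the class of $\mathcal C_{L,S}$. The eTNC asserts that $\Omega(L/K)=1$. This obstruction is independent of $S$ and of $T$-modification, and is compatible with quotients and with $\res$ \cite{Bur01,BKS16}. It is trivial for $L=K$ by the class number formula.

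\begin{lem}\label{mc}
Assume the eMC for all abelian extensions. Then the Interpolation Conjecture always holds, and there are abelian-integral classes $\Omega(L_\infty/K)\in\Hom(R(\cG),\C_p^\times)/\Det(\cG)$, compatible with quotients and with $\res$, such that for any representative $u$:
\begin{enumerate}[i)]
\item $u^n\in\Det(\cG)$ if and only if some $\zeta$ has $\partial(\zeta)=n\mathfrak c$ and $\psi_\chi(\zeta)=F_\chi^n$ for all $\chi$.
\item If $u$ is $\mu_p$-valued, some $\zeta$ has $\partial(\zeta)=\mathfrak c$ and $\psi_\chi(\zeta)/F_\chi\in\mu_p$ for all $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
The Interpolation Conjecture reduces to linear characters \cite[\S3.3.3]{MG22}. The map $\partial$ is surjective \cite[\S2.5]{MG22}, so choose $\xi$ with $\partial(\xi)=\mathfrak c$. Let $\Gamma_K=\Gal(K_\infty/K)$, and let $v(\chi)\in\cQ^c(\Gamma_K)^\times$ be the image of $F_\chi/\psi_\chi(\xi)$ under the embedding $j_\chi$ of \cite[\S2.4]{MG22}. Extend $v$ multiplicatively to $R(\cG)$. Twisting $\chi$ by a character $\rho$ of $\Gamma_K$ twists $v(\chi)$ by $\rho$.

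The proofs in \cite[\S3.2]{MG22} show that changing a parameter multiplies the $F_\chi$ by the reduced norms of an element of $K_1(\cQ(\cG))$, and adds the boundary of that element to $\mathfrak c$. Those in \cite[\S\S3.3.1--3.3.2]{MG22} show that $(F_\chi)$ and $\mathfrak c$ are compatible with quotients and with restriction to open subgroups. So, modulo reduced norms from $K_1(\Lambda(\cG))$, the function $v$ is independent of all choices and has the same compatibilities.

By hypothesis, $\chi\mapsto v(\ind_U^\cG\chi)$ is then given on linear characters by a unit of $\Lambda(U^{ab})$. Hence every $v(\chi)$ is a unit power series. We let $u(\chi)$ be its augmentation and $\Omega(L_\infty/K)$ the class of $u$. Multiplying $\xi$ by $x\in\Lambda(\cG)^\times$ divides $u$ by $\Det(x)$. The series $v(\chi)$ is determined by its values $u(\chi\rho)$, so i) and ii) follow from the localisation sequence.
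\end{proof}

By compactness, a single homomorphism $u^{TN}\colon R(G)\to\C_p^\times$ represents all the $\Omega(L/\Q)$. Under the hypothesis of lemma \ref{mc}, a single $u^{MC}$ likewise represents all the $\Omega(L_\infty/\Q)$. Their restrictions $\res_{G_K}$ represent the obstructions over $K$. The abelian eTNC says precisely that $u^{TN}$ is abelian-integral.

\begin{sett}\label{sA}
$K$ is totally real and $L/K$ is Galois with group $E=C\times P$. We fix:
\begin{itemize}
\item A totally odd character $\theta$ of $C$ such that the Dirichlet character $g\mapsto\theta(g\cO_K)\omega(g)^{-[K:\Q]}$ is non-trivial. We let $e\in\Z_p[C]$ be the primitive idempotent with $\theta(e)=1$, and $k$ the residue field of $\Z_p[\theta]$. The character $\eta=\omega\theta^{-1}\colon G_K\to k^\times$ is totally even and non-trivial.
\item A finite set $S$ of places of $K$ containing the archimedean, $p$-adic and ramified ones.
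\item For $C\le U\le E$, the element $\Theta_U\in\Q[U^{ab}]$ with $\chi(\Theta_U)=L_S(\chi^{-1},0)$.
\end{itemize}
\end{sett}

\begin{lem}\label{stick}
Setting \ref{sA}. For $u=u^{TN}$ or $u^{MC}$, the module $eH^2(\cO_{L,S},\Z_p(1))$ is presented by a square matrix $A$ over $e\Z_p[E]$ such that $u_U\Det(A)_U=e\Theta_U$ for all $C\le U\le E$.
\end{lem}

\begin{proof}
The archimedean places do not contribute to $eY_S(L)$. Duality therefore identifies $e\mathcal C_{L,S}$ with $eR\Gamma(\cO_{L,S},\Z_p(1))[1]$. The reduction of this complex to $k$ is $R\Gamma(G_{K,S},k(\eta))[1]$. By the Euler characteristic formula, its cohomology has the same dimension in degrees $0$ and $1$ and vanishes elsewhere. As $e\Z_p[E]$ is local, the complex is given by a square matrix $A$, which we may take to be non-empty.

For linear $\chi$ with $\chi(e)=1$, the values $\chi(\Det(A)_U)$ and $L_S(\chi^{-1},0)$ both vanish exactly when $\chi$ occurs in $X_S(L)$. For the other $\chi$, their ratio is by definition a representative of $\Omega(L/K)$. Multiplying a row of $A$ by a unit gives the claim for $u^{TN}$.

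For $u^{MC}$, apply the same argument to $LK_\infty/K$ and take the resulting matrix as the $e$-part of $\xi$. For linear $\chi$ in this part, $F_\chi$ is the Deligne--Ribet series, which interpolates $L_S(\chi^{-1}\rho^{-1},0)$ for every $\rho$ (cf.\ \cite[\S4.2]{MG22}). Now take augmentations.
\end{proof}

\subsection{Class field theory}

We use the following facts from \cite[chapters IX and XII]{NSW}. Finitely many local characters of finite order are the components of a global character. This can be chosen of order dividing $n$ if the local orders divide $n$ and $8\nmid n$. An element which is everywhere locally a $p^k$-th power is one globally. Finally, $G_w\cap G_{w'}=1$ for $w\neq w'$.

For a finite set $S$ of places of $K$ containing the archimedean and $p$-adic ones, let $K_{S,N}$ be the extension of $K(\mu_{p^N})$ cut out by $H^1(G_{K,S},\mu_{p^N})$.

\begin{lem}\label{aux}
Given $c_v\in H^1(K_v,\Z/p^N)$ for $v\in S$, there is a $\sigma\in\Gal(K_{S,N}/K(\mu_{p^N}))$, trivial if all $c_v$ vanish, with the following property. Suppose distinct primes $q_i\notin S$ have Frobenius elements in this group with product $\sigma$. Then some $\tau\colon G_K\to\Z/p^N$ has components $c_v$ on $S$, is totally ramified at each $q_i$, and is unramified at all other primes outside $S$.
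\end{lem}

\begin{proof}
As $p$ is odd, Kummer theory identifies the Galois group with the dual of $H^1(G_{K,S},\mu_{p^N})$ once a generator of $\mu_{p^N}$ is fixed. Let $\sigma$ correspond to $y\mapsto-\sum_v\langle c_v,y\rangle_v$. The Frobenius at $q_i$ corresponds to local pairing with a totally ramified class $s_i$. So the family $(c_v,s_i)$ annihilates $H^1(G_{K,S},\mu_{p^N})$. By Poitou--Tate duality it is global, up to unramified classes at the $q_i$.
\end{proof}

\section{An induction theorem for the absolute Galois group}

This section proves theorem \ref{D}. Call a function on $G$ \textbf{monomial} if it is a finite sum of functions $\ind_U^G\varphi$ with $U$ open and $\varphi\colon U^{ab}\to\Z_p$ locally constant. By Mackey's formula these form a ring $\cM$, and our strategy is to determine which conjugacy classes it separates. Write $g\sim g'$ if $f(g)\equiv f(g')\bmod p$ for all $f\in\cM$.

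\begin{lem}\label{sw}
\leavevmode
\begin{enumerate}[i)]
\item The indicator function of an open and closed union of $\sim$-classes lies in $\cM$.
\item If $g\sim g'$, then $g$ and $g'$ have the same image in $G^{ab}$, and $g_{p'}$ is conjugate to $g'_{p'}$.
\end{enumerate}
\end{lem}

\begin{proof}
The elements of $\cM$ factoring through a given finite quotient form a $p$-adically closed set. So for $f\in\cM$ and $a\in\Z$, the indicator $\lim_n(1-(f-a)^{p-1})^{p^n}$ of $\{f\equiv a\bmod p\}$ lies in $\cM$. By compactness, a set as in i) is a finite Boolean combination of such sets. Part ii) follows by testing on the functions on $G^{ab}$ and on the functions $b_x$ of (D5).
\end{proof}

\subsection{Elements outside the decomposition groups}

Call a place \textbf{bad} for a finite quotient of $G$ if $p$ divides the order of its inertia group in that quotient.

\begin{lem}\label{poly}
Let $T,T'$ be disjoint finite sets of primes and $n\ge2$. There is a monic $\phi\in\Z[X]$ of degree $n$ which is irreducible modulo each $\ell\in T$, splits over $\Q_\ell$ for each $\ell\in T'$, and whose splitting field has no bad place.
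\end{lem}

\begin{proof}
Enlarge $T$ so that $T\cup T'$ contains all primes up to $n$. The conditions at $T\cup T'$, with distinct roots, follow from suitable congruences on the coefficients. Choose the non-constant coefficients accordingly and with $\operatorname{disc}(\phi')\neq0$. For the finitely many other primes $q$ dividing $\operatorname{disc}(\phi')$, we can also choose the constant term so that $\phi$ is separable modulo $q$, because $q>n$. Modulo any remaining prime, the roots of $\phi$ have multiplicity at most $2$. Its inertia groups therefore have orbits of size at most $2$ on the roots, and are $2$-groups.
\end{proof}

\begin{lem}\label{level}
Suppose $h\in G$ lies in no $G_w$. There are arbitrarily small open normal subgroups $N$ such that $h\notin N$, and $h\notin G_wN$ for every $w$ which is bad for $G/N$.
\end{lem}

\begin{proof}
Start with any open normal $N_0$ not containing $h$. Choose open normal subgroups $N_0\supseteq N_1\supseteq N_2$ as follows, where $S_i$ denotes the set of primes ramified in $G/N_i$. We require $h\notin G_wN_{i+1}$ for all $w$ above $S_i$. This is possible because the union of these $G_w$ is compact. Let $N_3$ fix the splitting field given by lemma \ref{poly} for $T=S_1\setminus S_0$, $T'=S_2\setminus S_1$ and $n=[G:N_0]$.

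If $h\notin N_3$, take $N=N_2\cap N_3$. Its bad places lie above $S_2$. Those above $S_1$ are dealt with by $N_2$, and the others satisfy $G_w\subseteq N_3$.

If $h\in N_3$, take $N=N_1\cap N_3$. Its bad places lie above $S_1$, and only those above $T$ need attention. Suppose $h\equiv d\bmod N$ with $d\in G_w$ for such a $w$. Then $d\in N_3$, so $n\mid\deg d$. As $w$ is unramified in $G/N_0$, we get $d\in N_0$ and hence $h\in N_0$, a contradiction.
\end{proof}

\begin{lem}\label{cft}
Let $M/K$ be an extension of number fields with group $\langle x\rangle\times\langle z\rangle\cong(\Z/p)^2$, where $z$ fixes $\mu_{p^\infty}(M)$. Let $\chi$ be a character of order $p$ of $G_K$. Assume that its restriction to $M'=M^z$ is everywhere unramified, and locally trivial at the places ramified over $K$. If $y\in G_M^{ab}(p)$ and $y^{x-1}$ has finite order, then $\chi(y)=1$.
\end{lem}

\begin{proof}
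We have $G_M^{ab}(p)=\mathcal J/\mathcal R$, where $\mathcal J$ is the restricted product of the pro-$p$ completions of the $M_w^\times$ and $\mathcal R=\Z_p\otimes M^\times\subseteq\mathcal J$ \cite{Jau98}. Let $a\in\mathcal J$ represent $y$. Some $p^k$-th power of $a^{x-1}$ lies in $\mathcal R$, and it is a $p^k$-th power there by the local-global principle. So $a^{x-1}=tb$ with $t$ of finite order and $b\in\mathcal R$.

The norm $N_xb=N_xt^{-1}$ is then a root of unity $\zeta$, fixed by $x$ and $z$. Thus $N_x(N_zb)=\zeta^p=N_x\zeta$. Hilbert's theorem 90 gives $N_zb=\zeta c^{x-1}$ with $c\in\Z_p\otimes M'^\times$. The element $a'=N_z(a)/c$ represents the image of $y$ over $M'$, and $a'^{\,x-1}$ has finite order. So the divisor of $a'$ is $x$-invariant. It is therefore a combination of primes ramified over $K$ and divisors from $K$. The restriction of $\chi$ to $M'$ kills the former by hypothesis, and the latter because $\chi^p=1$.
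\end{proof}

\begin{prop}\label{sep}
If $g_p$ lies in no $G_w$ and $g'\sim g$, then $g'$ is conjugate to $g$.
\end{prop}

\begin{proof}
Take $N$ as in lemma \ref{level} for $h=g_p$, and let $H=G/N=\Gal(L/\Q)$. It suffices to find a monomial function which is a unit at $g$ and is supported on the conjugates of $gN$.

Choose primes $q_1\neq q_2$ which split completely in $L(\mu_p)$. Adjoin to $L$ the subfields of degree $p$ of the $\Q(\mu_{q_i})$. The resulting field $L'$ has group $H'=H\times\Delta$ with $\Delta\cong(\Z/p)^2$. The group $\Delta$ is generated by inertia at the $q_i$, so it fixes $\mu_{p^\infty}(L')$. Moreover:
\begin{equation}\label{star}
\text{if $w$ is bad for $H'$, then the image of $G_w$ in $H$ does not contain $g_p$.}
\end{equation}
Let $U\trianglelefteq W$ be the preimages in $G$ of $\langle g\rangle\subseteq H'$ and of its centraliser. Let $y$ be the image of $g$ in $U^{ab}(p)\otimes\Q$, and let $Q/U$ be a Sylow $p$-subgroup of the stabiliser of $y$ in $W/U$.

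\emph{The image of $Q$ in $H'$ is cyclic.} This image is the product of $\langle g_{p'}\rangle$ and a $p$-group. If it is not cyclic, it contains an element $x\notin\langle g\rangle$ of order $p$, because $p$ is odd. Since $g_p\neq1$ in $H$, we have $\langle g\rangle\cap\Delta=1$. So $\Delta$ is not the $p$-torsion of $\langle g,x\rangle$, and there is a $z\in\Delta$ outside $\langle g,x\rangle$. Let $M$ and $K$ be the fixed fields of $\langle g\rangle$ and $\langle g\rangle\times\langle x\rangle\times\langle z\rangle$. Let $\chi$ be a character of order $p$ of the latter group which kills $x$ and $z$.

By \eqref{star}, $\chi$ is locally trivial at every bad place of $M^z$. At the other places, $\chi$ and $M^z/K$ are unramified. Since $x$ fixes $y$, lemma \ref{cft} gives $\chi(g)=1$, which is absurd.

\emph{Construction of the function.} By the claim, congruence to $g$ in $H'$ can be tested in $Q^{ab}$. So there is a locally constant $\varphi\colon Q^{ab}\to\{0,1\}$, supported on elements congruent to $g$, such that $(\ind_Q^G\varphi)(g)$ is the cardinality of
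\[
\mathcal X=\{xQ\in W/Q:\ x^{-1}gx=g\text{ in }Q^{ab}(p)\otimes\Q\}.
\]
Indeed, only finitely many values of $\varphi$ have to be prescribed. Since $Q$ fixes $y$, the $p$-group $Q/U$ acts on $\mathcal X$ by left multiplication. Its fixed points are the $xQ\in\mathcal X$ with $x$ normalising $Q$.

For such an $x$, both $x^{-1}yx$ and $y$ are $Q$-invariant. The map $(U^{ab}(p)\otimes\Q)^Q\to Q^{ab}(p)\otimes\Q$ is injective, since its composition with the transfer is multiplication by $[Q:U]$. So $xQ\in\mathcal X$ if and only if $x$ fixes $y$. Thus $|\mathcal X|$ is congruent modulo $p$ to the index of a Sylow $p$-subgroup in its normaliser, which is a unit.
\end{proof}

\subsection{Comparison with totally real fields}

Let $\pi\colon G\to G^+$ be the restriction to the maximal totally real field $\Q^{tr}$.

\begin{lem}\label{tr}
If $g\in G_w$ and $g'\in G_{w'}$ satisfy $\pi(g)=\pi(g')$, then $g$ and $g'$ are conjugate.
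\end{lem}

\begin{proof}
By Krasner's lemma and weak approximation, every finite extension of $\Q_\ell$ is a completion of a totally real field. So $\pi$ is injective on each decomposition group. If $w$ and $w'$ agree on $\Q^{tr}$, conjugating $g'$ by an element of $\ker\pi$ makes $w=w'$, and then $g=g'$.

Otherwise $w$ and $w'$ already differ on a number field $F\subset\Q^{tr}$ fixed by $\pi(g)$, because $\pi(g)$ fixes both places. Any finite Galois extension of $F_w$ is generated by a root of a polynomial over $F$ which splits at $w'$ and at all real places. The splitting field is totally real and is fixed by $g'$, hence by $g$. So $g=1$, and then $g'=1$.
\end{proof}

\begin{proof}[Proof of theorem \ref{D}]
Consider a $\sim$-class $\mathcal E$ which is not a single conjugacy class, and let $g\in\mathcal E$. If $g_p\neq1$, then $g_p$ lies in some $G_w$ by proposition \ref{sep}. As $g$ centralises $g_p$ and distinct decomposition groups meet trivially, $g\in G_w$. If $g_p=1$, choose $g'\in\mathcal E$ not conjugate to $g$. By lemma \ref{sw} ii), $g$ is conjugate to $g'_{p'}$ and $g'_p\neq1$, so $g$ again lies in a decomposition group.

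The image in $G^{ab}$ of an element of $G_w\setminus I_w$ determines both its degree and the prime below $w$. It also differs from the image of any inertia element. This follows from the existence of Dirichlet characters with prescribed components. So $\mathcal E$ is contained either in $I=\bigcup_wI_w$, or in the union of the conjugates of one coset $gI_w\subseteq G_w$.

Let $\mathcal Z$ be the union of $I$ and the $G_w$ with $w$ above $S$. It is closed, since every open normal subgroup contains the inertia groups above almost all primes. By lemma \ref{tr}, $f|_{\mathcal Z}$ descends to a locally constant function on a closed subset of the profinite space of conjugacy classes of $G^+$. Extend it to a locally constant class function $f_1$ on $G^+$.

For $w$ not above $S$, the function $f_1$ equals $f(1)$ on $I_w$, and hence on an open subgroup $G_w'\supseteq I_w$ of $G_w$. Choose an even Dirichlet character as follows. It is trivial on the $G_w$ above $S$. At the finitely many primes outside $S$ where $f_1$ is ramified, its kernel meets $G_w$ in $G'_w$. Let $\iota$ be the indicator function of its kernel, and set $f^+=\iota f_1$.

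The function $\varepsilon\iota$ is constant on $\mathcal E$, and equals $1$ on the $G_w$ above $S$. We check that $f-\varepsilon f^+$ is constant on $\mathcal E$.
\begin{itemize}
\item If $\mathcal E$ meets some $G_w$ above $S$, then $\mathcal E\subseteq\mathcal Z$ and the function vanishes on $\mathcal E$.
\item If it does not and $\mathcal E\subseteq I$, then $f=f_1=f(1)$ on $\mathcal E$.
\item Otherwise $\mathcal E$ lies in the conjugates of a coset $gI_w$ with $w$ not above $S$. There $f$ is constant, and either $f_1$ is constant or $\iota=0$.
\end{itemize}
Lemma \ref{sw} i), applied to the level sets of $f-\varepsilon f^+$, concludes the proof.
\end{proof}

\section{Logarithms and congruences}

We now linearise the problem so that theorem \ref{D} can be applied. Let $u$ be abelian-integral on $R(H)$. Extend $\log u$ linearly to all locally constant class functions, write $f^{(p)}(g)=f(g^p)$, and set
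\[
\Log_u(f)=\log u\big(f-\tfrac1pf^{(p)}\big).
\]
We say that $\Log_u$ is \textbf{integral} if it maps $\Z_p$-valued functions to $\Z_p$. By (D1), it always does so for functions on $H^{ab}$.

\subsection{Integral logarithms}

\begin{prop}\label{logind}
Let $U$ be open in $H$.
\begin{enumerate}[i)]
\item $\Log_u(\ind_U^H\varphi)\in\Z_p$ for every locally constant $\varphi\colon U^{ab}\to\Z_p$.
\item If $\Log_u$ is integral, so is $\Log_{\res_Uu}$.
\end{enumerate}
\end{prop}

\begin{proof}
For a class function $\varphi$ on $U$, let $J_n\varphi(g)=\sum\varphi(x^{-1}g^{p^n}x)$. Here the sum runs over the cycles of length $p^n$ of $g$ on $H/U$, and $xU$ is a point of the cycle. So $J_0=\ind_U^H$. Comparing the cycles of $g$ and $g^p$ gives
\[
(J_0\varphi)^{(p)}=J_0(\varphi^{(p)})+pJ_1\varphi,\qquad (J_n\varphi)^{(p)}=pJ_{n+1}\varphi\quad(n\ge1).
\]
Hence $\Log_{\res_Uu}(\varphi)=\Log_u(\sum_nJ_n\varphi)$, which proves ii). For i), the first identity reduces us to showing that $\log u(J_1\varphi)\in\Z_p$.

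Let $c$ be a $p$-cycle in the symmetric group of $H/U$. Its centraliser $H_c$ in $H$ acts on the support of $c$ through a homomorphism $\nu\colon H_c\to\langle c\rangle$. An element $g$ has $c$ among its cycles exactly when $g\in H_c$ and $\nu(g)=c$. In that case $g^p$ is the transfer of $g$ to $\ker\nu$. Fix $xU$ in the support, and let $\varphi_c(g)$ be $\varphi(x^{-1}g^px)$ if $\nu(g)=c$ and $0$ otherwise. Then $\varphi_c$ factors through $H_c^{ab}$, and $J_1\varphi$ is the sum of the $\ind_{H_c}^H\varphi_c$ over the $H$-orbits of $p$-cycles. Finally $\varphi_c^{(p)}=0$, so $\log u(\ind\varphi_c)=\Log_{\res_{H_c}u}(\varphi_c)\in\Z_p$.
\end{proof}

\begin{prop}\label{elem}
Let $E=C\times P$, and let $u$ be abelian-integral on $R(E)$ with $\Log_u$ integral. Then $u=\Det(x)\,t$ with $x\in\Z_p[E]^\times$ and $t$ of the following form. For each character $\theta$ of $C$ and each $V\le P$ there is a $t_{\theta,V}\in V^{ab}$ such that
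\[
t(\ind_{C\times V}^E\theta\chi)=\chi(t_{\theta,V})\quad\text{for linear }\chi,\qquad t_{\theta,V}^p=1,\qquad t_{\theta,P}=1.
\]
In particular, $t$ is $\mu_p$-valued.
\end{prop}

\begin{proof}
We may treat one Galois orbit of characters $\theta$ at a time. Let $\cO=\Z_p[\theta]$. By equivariance, $\chi\mapsto\log u(\theta\chi)$ is given by an $\cO[1/p]$-combination $\ell$ of classes of $P$, and the combination attached to $\theta^p$ is its Frobenius conjugate. The hypothesis therefore says that $(1-\Phi/p)\ell$ has coefficients in $\cO$. Its image in $\cO[P^{ab}]$ is $\Log$ of a unit. By (D2), it equals $\Log x$ for some $x\in\cO[P]^\times$.

The operator $1-\Phi/p$ is injective, as the powers of $\Phi$ are eventually periodic. So $\ell=\log x$, and $t=u(\theta\,\cdot)/\Det(x)$ has finite order. By (D2), each $t_V$ lies in $\mu(\cO)\times V^{ab}$. After multiplying $x$ by an element of $\mu(\cO)\times P$, we have $t_P=1$.

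Let $V\le U\le P$ have index $p$. For $\chi$ linear on $U$, the character $\ind_V^U(\chi|_V)$ is the sum of the $p$ twists of $\chi$ by characters of $U/V$. So $t_V$ has image $t_U^p$ in $\mu(\cO)\times U^{ab}$. By descending induction, every $t_V$ lies in $V^{ab}$. Since $t_V$ is $U$-invariant, applying the transfer gives $t_V^p=\ver(t_U)^p$. So $t_V^p=1$, again by induction.
\end{proof}

\subsection{A Burnside ring}\label{s:burn}

Let $E=Z\times P$ with $Z$ any finite abelian group. In this subsection, all subgroups of $E$ contain $Z$. A \textbf{labelled set} is a finite $E/Z$-set $T$ with a conjugation-equivariant family of labels $a_t\in E_t^{ab}$, where $E_t$ is the stabiliser of $t$. For $U\le E_t$, let $a_{t,U}\in U^{ab}$ be the transfer of $a_t$, and put
\[
[T]=\Big(\sum_{t\in T^U}a_{t,U}\Big)_U\in\prod_U\Z_p[U^{ab}].
\]
Products of labelled sets show that the $\Z_p$-span $\cB(E)$ of these tuples is a subring. The tuples $[T]$ are dense in it. For a positive integer $c$, the set of maps $P\to\{1,\dots,c\}$ shows that $(c^{[E:U]})_U\in\cB(E)$. The idempotents of $\Z_p[Z]$, as constant tuples, lie in $\cB(E)$ because they are invariant under $z\mapsto z^p$.

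For $U\trianglelefteq W\le E$, inversion with the M\"obius function $\mu$ of the subgroup lattice gives
\begin{equation}\label{mob}
\sum_{U\le Q\le W}\mu(Q/U)\ver([T]_Q)=\sum_{t\,:\,W\cap E_t=U}a_{t,U}.
\end{equation}
Let $\mathcal T_U\subseteq\Z_p[U^{ab}]$ be the image of the trace of $N_E(U)/U$. We record three properties.
\begin{enumerate}[(B1)]
\item If $r\in\cB(E)$ and $r_Q=0$ for all $Q\supsetneq U$, then $r_U\in\mathcal T_U$. This is \eqref{mob} for $W=N_E(U)$.
\item The orbit $E/U$ with label $a\in U^{ab}$ has $U$-component the trace of $a$. Its $Q$-component vanishes unless $Q$ is conjugate into $U$.
\item If $r\in\cB(E)$ and $[U:V]=p$, then $r_V-\ver(r_U)$ is a trace for $U/V$, again by \eqref{mob}.
\end{enumerate}

\begin{lem}\label{wall}
For every square matrix $A$ over $\Z_p[E]$, the tuple $(\Det(A)_U)_U$ lies in $\cB(E)$.
\end{lem}

\begin{proof}
By continuity we may assume that the entries are sums of group elements. Form the directed graph on $E\times\{1,\dots,n\}$ with an edge $(x,i)\to(xg,j)$ for each occurrence of $g$ in $A_{ij}$. Let $T$ consist of the $Z$-invariant sets of edges with exactly one edge leaving and one entering each vertex.

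An element $t\in T^U$ is a $U$-equivariant permutation of the vertices. In terms of orbit representatives it is a monomial matrix over $U$. Let $a_{t,U}\in U^{ab}$ be the product of its entries. By the definition of the transfer, this makes $T$ a labelled set. Leibniz's formula reads $\Det(A)_U=\sum_{t\in T^U}\pm a_{t,U}$, with the sign of the permutation induced on $U$-orbits. As $[U:Z]$ is odd, each cycle on $U$-orbits lifts to an odd number of cycles on $Z$-orbits, with lengths of the same parity. So the sign does not depend on $U$, and our tuple is a difference of two tuples $[T^\pm]$.
\end{proof}

\begin{lem}\label{neck}
Let $E=C\times P$ and $Z=C$. If $u$ is abelian-integral on $R(E)$ and $(u_U)_U\in\cB(E)$, then $\Log_u$ is integral.
\end{lem}

\begin{proof}
It suffices to treat the indicator $f$ of the class of an element $g$ with $g_p\neq1$. Indeed, the indicator of $c\in C$ differs by a sum of these from that of $cP$, which is a function on $E^{ab}$.

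Let $U=C\times\langle g_p\rangle$, and let $W$ be the centraliser of $g$. Then
\[
[W:U]\,f=\ind_U^E1_g,\qquad [W:U]\,f^{(p)}=p\sum_{h^p=g}\ind_{\langle U,h\rangle}^E1_h.
\]
For $U\le Q\le W$, the transfer to the central subgroup $U$ is $h\mapsto h^{[Q:U]}$. If it takes the value $g$, then the Sylow $p$-subgroup of $Q$ is cyclic. In that case $\mu(Q/U)=0$ unless $[Q:U]\le p$. It follows that $[W:U]\Log_u(f)$ is the coefficient of $g$ in
\[
\sum_{U\le Q\le W}\mu(Q/U)\ver(\log u_Q).
\]
Choose $m$ prime to $p$ such that $b=(1-u_Q^m)_Q\in\cB(E)$ is topologically nilpotent, so that $m\log u_Q=-\sum_nb_Q^n/n$. It is enough to show that the coefficient of $g$ in $\sum_Q\mu(Q/U)\ver(b_Q^n)$ lies in $n[W:U]\Z_p$ for every $b\in\cB(E)$. By density we may assume $b=[T]$.

By \eqref{mob}, this coefficient counts the $n$-tuples in $T^U$ which have trivial stabiliser in $W/U$ and whose labels $a_{t,U}$ multiply to $g$. The group $W/U$ acts on these tuples and preserves their labels. The Sylow $p$-subgroup of $\Z/n$ acts by rotation. Suppose a non-trivial element of the product of the two groups fixed a tuple. Its rotation would be non-trivial and would preserve the sequence of labels. Then $g$ would be a $p$-th power in $U$, which it is not. So the action is free, and the divisibility follows.
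\end{proof}

\section{Totally odd characters}

This section shows that $\Log_u$ is integral on the functions $\varepsilon f^+$ of theorem \ref{D}, for suitable $\varepsilon$.

\begin{sett}\label{sB}
Either the abelian eTNC holds and $u=u^{TN}$, or the abelian eMC holds and $u=u^{MC}$. In both cases $u$ is abelian-integral and satisfies lemma \ref{stick}.
\end{sett}

By that lemma, $u$ is a quotient of a Stickelberger element by a determinant. We show that both lie in $\cB$, and then enlarge the extension until the determinant can be cancelled.

\subsection{Stickelberger elements}\label{s:eis}

We use the $q$-expansion principle over $\Q$ in the following form \cite[(0.3)]{DR80}. Let $p\mid M$, and let $f_n\in M_n(\Gamma_1(M),\Q_p)$ be finitely many forms such that the non-constant coefficients of $\sum f_n$ lie in $\Z_p$. Then for every positive integer $g$ prime to $M$, the constant term of $\sum(g^n\langle g\rangle f_n-f_n)$ lies in $\Z_p$.

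\begin{prop}\label{eis}
Setting \ref{sA}. Write $E=Z\times P'$ with $Z\supseteq C$ abelian and $P'$ a $p$-group. Then $(e\Theta_U)_{U\supseteq Z}\in\cB(E)$.
\end{prop}

\begin{proof}
For $U\supseteq Z$ with fixed field $F$, let $[\mathfrak a]\in U^{ab}$ denote the Artin symbol, and set
\[
\mathcal E_U=2^{-[F:\Q]}\Theta_U+\sum_{n\ge1}q^n\sum_{(\nu,\mathfrak a)}[\mathfrak a]^{-1}.
\]
Here $\nu\in\cO_F$ is totally positive with $\tr_{F/\Q}\nu=n[F:K]$, and $\mathfrak a$ is a divisor of $\nu$ prime to $S$. For totally odd $\chi$, consider the Hilbert Eisenstein series of weight one attached to $1$ and $\chi^{-1}$, with modulus divisible by the finite primes of $S$ \cite[proposition 2.1]{DDP11}. Restricting it to the diagonal and applying the Hecke operator $U_{[F:K]}$ gives $\chi(\mathcal E_U)$. Note that $[F:K]$ is a power of $p$. So for a suitable $M$, the series $e\mathcal E_U$ is modular of weight $[F:\Q]$ on $\Gamma_1(M)$, and $\langle g\rangle$ acts on it as $[g\cO_F]^{-1}$.

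For fixed $n$, the pairs $(\nu,\mathfrak a)$ over $F$ are exactly the $U$-invariant pairs over $L^Z$, as $L/K$ is unramified outside $S$. Extension of ideals corresponds to transfer. So the coefficients of $q^n$ form a tuple in $\cB(E)$. Apply the $q$-expansion principle to $\lambda((e\mathcal E_U)_U)$ for every $\Q_p$-linear form $\lambda$ with $\lambda(\cB(E))\subseteq\Z_p$. This gives
\[
\Big(\big(g^{[F:\Q]}[g\cO_F]^{-1}-1\big)\,2^{-[F:\Q]}\,e\Theta_U\Big)_U\in\cB(E).
\]
The tuples $(2^{[F:\Q]})_U$ and $(g^{[F:\Q]}[g\cO_F]^{-1}-1)_U$ lie in $\cB(E)$. Choose $g$ with $\theta(g\cO_K)\neq\omega(g)^{[K:\Q]}$. Then their $e$-parts are componentwise units. They are therefore units of the finite $\Z_p$-algebra $e\cB(E)$, and can be cancelled.
\end{proof}

\subsection{Auxiliary extensions}

\begin{lem}\label{hor}
Setting \ref{sA}. There is a constant $b$ such that for every $N$ we can find a finite set $S_N\supseteq S$ and a character $\tau\colon G_{K,S_N}\to\Delta_N=\Z/p^N$, totally ramified at some prime outside $S$, with
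\[
\dim_kH^2\big(G_{K,S_N},k[\Delta_N](\eta)\big)\le b.
\]
\end{lem}

\begin{proof}
Let $V=k(\eta)$, whose Cartier dual is $V'=k(\theta)$. Enlarge $S$ so that $H^1(G_{K,S},V')$ injects into the sum of its localisations at $S$. For all finite $\Sigma\supseteq S$, Poitou--Tate duality then gives $H^2(G_{K,\Sigma},V)=\bigoplus_{v\in\Sigma}H^2(K_v,V)$. This space has dimension at most $|\Sigma|$, and $H^1(G_{K,\Sigma},V)$ has the same dimension.

Consider pairs $(\Sigma,\tau)$ where $\tau\colon G_{K,\Sigma}\to\Z/p^N$ has a reduction $\bar\tau$ modulo $p$ which is non-zero at every finite $v\in\Sigma$. Lemma \ref{aux} provides one with $|\Sigma|=|S|+1$, totally ramified at the new prime. Let $\delta\colon H^1(G_{K,\Sigma},V)\to H^2(G_{K,\Sigma},V)$ be the cup product with $\bar\tau$. We show that a non-zero kernel can be made smaller by adding one prime.

Let $0\neq a\in\ker\delta$. As $\delta$ is not surjective, its image is annihilated by some non-zero $(d_v)\in\bigoplus_{v\in\Sigma}H^0(K_v,V')$. The non-zero family $(\bar\tau\cup d_v)$ then annihilates $H^1(G_{K,\Sigma},V)$. So it is the localisation of a class $y\in H^1(G_{K,\Sigma},V')$.

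Let $K'=K_{\Sigma,N}(\eta)$. The group $\Gal(K'/K(\mu_p,\eta))$ is a $p$-group whose $G_K$-composition factors are $\Z/p$ or $\mu_p$. Neither $\eta$ nor $\theta$ equals $1$ or $\omega$. Hence $a$ and $y$ restrict to non-zero homomorphisms on $G_{K'}$. By Chebotarev's theorem there is a prime $q\notin\Sigma$, split in $K'$, at which both are non-zero. Lemma \ref{aux} gives a character $\tau_q$ which is locally trivial on $\Sigma$ and totally ramified at $q$. Pass to the pair $(\Sigma\cup\{q\},\tau+\tau_q)$.

Let $x$ lie in the new kernel. Then $\langle x,y\rangle_v=0$ for $v\in\Sigma$, and so $\langle x,y\rangle_q=0$ by reciprocity. Thus $x$ is unramified at $q$, and $x\in\ker\delta$. But $a$ is not in the new kernel, since at $q$ a non-zero unramified class has non-zero cup product with a ramified one.

After at most $|S|+1$ steps, $\delta$ is bijective. Write $k[\Delta_N]=k[X]/X^{p^N}$, and let $\mathcal H$ be the group in the statement for $S_N=\Sigma$. The functor $H^2$ is right exact, and $\pm\delta$ is the connecting map for the coefficients $V\otimes k[X]/X^2$. So $\mathcal H/X^2\mathcal H\cong\mathcal H/X\mathcal H$. By Nakayama's lemma $X\mathcal H=0$, and $\dim\mathcal H\le|\Sigma|\le2|S|+2$.
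\end{proof}

\begin{prop}\label{div}
Settings \ref{sA} and \ref{sB}. There is an $x\in\Z_p[\theta][P]^\times$ such that $\log u(\ind_{G_K}^G\theta\chi)=\log\Det(x)(\chi)$ for all $\chi\in R(P)$.
\end{prop}

\begin{proof}
It suffices to prove that $(eu_U)_U\in\cB(E)$, where $Z=C$. Lemma \ref{neck} and proposition \ref{elem} then apply to the function which equals $u$ on the characters belonging to $e$ and $1$ on the others.

For each $N$, adjoin to $L$ the extension given by lemma \ref{hor}. The Galois group becomes $E\times\Delta_N$, and we form $\cB(E\times\Delta_N)$ with $Z=C\times\Delta_N$. Let $r^N$ be the $e$-part of the tuple attached to $u$. Let $d^N$ be the tuple of determinants of the matrix $A$ of lemma \ref{stick} for the set $S_N$. By lemma \ref{wall} and proposition \ref{eis}, $d^N$ and $r^Nd^N$ lie in $\cB(E\times\Delta_N)$.

The reduction of $A$ to $k[\Delta_N]=k[X]/X^{p^N}$ presents the group of lemma \ref{hor}. So for $p^N>b$, the image of $d^N_E$ in this ring has order at most $b$ in $X$. The image of $d_U^N$ is its $[E:U]$-th power, because all composition factors of $k[E/U]$ are trivial.

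Pass to a subsequence along which the images of $r^N$ and $d^N$ over $E\times\Delta_n$ converge for every $n$. The limits $r$ and $d$ are conjugation-invariant tuples with components in $e\Z_p[U^{ab}][[X]]$. Both $d$ and $rd$ lie in $\cB_\infty=\varprojlim_ne\cB(E\times\Delta_n)$. Each $d_U$ has non-zero image in $k[[X]]$, and $r$ specialises to $(eu_U)_U$ at $X=0$. Properties (B1) and (B2) pass to the limit, with $\mathcal T_U[[X]]$ in place of $\mathcal T_U$.

We show that $r\in\cB_\infty$ by clearing its components in order of decreasing $|U|$. Suppose that, after subtracting an element of $\cB_\infty$, we have $r_Q=0$ for all $Q\supsetneq U$. By (B1), $r_Ud_U\in\mathcal T_U[[X]]$. The ring $\mathcal A=e\Z_p[U^{ab}]^{N_E(U)}/e\mathcal T_U$ is zero, or finite and local with residue field $k$. So $d_U$ is a unit of $\mathcal A((X))$, and $r_U\in\mathcal T_U[[X]]$. By (B2), we can now clear the components at the conjugates of $U$ without disturbing those already cleared. Hence $r\in\cB_\infty$, and setting $X=0$ concludes the proof.
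\end{proof}

\section{From abelian to arbitrary extensions}

We can now combine the results of the three preceding sections.

\begin{prop}\label{int}
Setting \ref{sB}. The functional $\Log_u$ is integral.
\end{prop}

\begin{proof}
Let $f$, $S$ and $f^+$ be as in theorem \ref{D}, with $f^+$ defined on $H=\Gal(L/\Q)$ and $L$ totally real. Choose a prime $l\nmid p(p-1)|H|$, and an odd Dirichlet character $\varepsilon$ of order $2l$ which is locally trivial on $S$. Take $\cO$ large. By proposition \ref{logind} i), it suffices to show that $\Log_u(\varepsilon f^+)\in\cO$.

Use the identity \eqref{brauer} for $H$. For every character $\theta'$ of $C_i$, the character $\varepsilon\theta'$ satisfies the conditions of setting \ref{sA} over $K=L^{E_i}$. Indeed, the Dirichlet character appearing there has order divisible by $l$. Proposition \ref{div}, applied to all $\theta'$, yields $x_i\in\cO[E_i]^\times$ with
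\[
\log u\big(\varepsilon\chi\ind_{E_i}^H\theta_i\big)=\log\Det(x_i)(\chi)\qquad(\chi\in R(H)).
\]
So $\log u(\varepsilon\,\cdot)$ is given by $\sum c_i\log x_i$. By equivariance, $\log u(\varepsilon^p\,\cdot)$ is given by the Frobenius conjugate of this element. Thus $\Log_u(\varepsilon f^+)$ is the value of $f^+$ on $\sum c_i\Log x_i$, which lies in $\cO$ by (D1).
\end{proof}

\begin{thm}\label{rigid}
Setting \ref{sB}. Let $L/K$ be a Galois extension of number fields with group $H$, and write $u|H$ for the restriction of $\res_{G_K}u$ to $R(H)$.
\begin{enumerate}[i)]
\item For $\cO$ large, $u|H=\Det(x)\,t$ with $x\in\cO[H]^\times$ and $t$ a $\mu_p$-valued function. If $H=C\times P$, one can take $\cO=\Z_p$.
\item If no ramification index of $LK_\infty/K_\infty$ is divisible by $p$, then $u|H\in\Det(H)$.
\item If $u|H'\in\Det(H')$ for all extensions whose group $H'$ has an abelian normal subgroup of index $p$, then $u|H\in\Det(H)$.
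\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that $H=C\times P$. Part i) follows from propositions \ref{int}, \ref{logind} ii) and \ref{elem}.

For ii), let $\chi$ be a linear character of $V\le P$, viewed over the fixed field $F$ of $C\times V$. The reciprocity image of a root of unity in $F_w$ is an inertia element. It fixes $F_\infty$ because it has finite order. By hypothesis $\chi$ kills it. So $\chi$ is locally everywhere the $p$-th power of a character. It is then a $p$-th power globally, since $H^2(F,\Z/p)$ injects into the product of its localisations.

Enlarge $P$ to a Galois $p$-group $P'$ over $K$ such that each of these finitely many $\chi$ has a $p$-th root $\chi'$ on the preimage $V'$ of $V$. Write $u|(C\times P')=\Det(x')\,t'$ as in proposition \ref{elem}. Then $t'(\ind\theta\chi)=\chi'(t'_{\theta,V'})^p=1$. So $t'$ is trivial on $R(H)$, as required.

For iii), suppose the $t$ of proposition \ref{elem} is non-trivial. Take $V$ maximal with $t_{\theta,V}\neq1$ for some $\theta$. Then $V\neq P$, so $V$ has index $p$ in some $U\le P$. By hypothesis, $t$ restricts to a determinant on $C\times U/[V,V]$. Lemma \ref{wall} and (B3) show that $t_{\theta,V}-1$ is a trace for $U/V$ in $\Z_p[\theta][V^{ab}]$. This is impossible, because the coefficient of the identity in a trace is divisible by $p$.

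Now let $H$ be arbitrary. Write $u|H=u'u''$, where $u'$ has values of order prime to $p$ and $u''$ has values in the principal units. The compact group $\Det(\cO[H]^\times)$ is stable under this decomposition. By (D4), $u'$ factors through the Grothendieck group of modular representations. So it is congruent to the determinant of a unit, lifted from the semisimple quotient of $\cO[H]$. Hence $u'\in\Det(\cO[H]^\times)$.

By \eqref{brauer}, $u''(\chi)=\prod_iu''(\ind_{E_i}^H(\theta_i\cdot\chi|_{E_i}))^{c_i}$. Twisting by $\theta_i$ preserves $\Det(\cO[E_i]^\times)$, so the case already treated gives i). In ii) and iii) it gives $u|H\in\Det(\cO[H]^\times)$, and we conclude by (D3).
\end{proof}

\begin{proof}[Proof of theorems \ref{B} and \ref{C}]
By theorem \ref{rigid} i) and (D3), $(u|H)^p\in\Det(H)$. The function $t$ is equivariant over $\cO[1/p]$, which does not contain $\mu_p$. So $t=1$ if all characters of $H$ are rational, and then $u|H\in\Det(H)$ by (D3). With parts ii) and iii), this proves theorem \ref{C} for $u=u^{TN}$.

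For theorem \ref{B}, take $u=u^{MC}$. Apply theorem \ref{rigid} to the finite quotients of $\cG$, pass to the limit by compactness, and use lemma \ref{mc}. For part iv), note that having an abelian normal subgroup of index $p$ is preserved on adjoining the cyclotomic $\Z_p$-extension.
\end{proof}

\section{The Rubin--Stark conjecture}

It remains to prove theorem \ref{A}. Let $M/K$ be abelian with group $H$. Let $S$ contain the archimedean and ramified places, and let $T$ be disjoint from $S$ with $\cO_{M,S,T}^\times$ torsion-free. Let $V\subsetneq S$ consist of $r$ places which split completely in $M$. Choose a place $w_v$ above each $v\in V$, and a place $w_0$ above $S\setminus V$. The \textbf{Rubin--Stark element} $\epsilon\in\C\otimes\bigwedge^r\cO_{M,S,T}^\times$ is the element with regulator
\[
\lim_{s\to0}s^{-r}\sum_\chi L_{S,T}(\chi^{-1},s)\,e_\chi\cdot\bigwedge_{v\in V}(w_v-w_0).
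\]
The $p$-part of the conjecture \cite[conjecture B$'$]{Rub96} asserts that $\phi(\epsilon)\in\Z_p[H]$ for all $\phi\in\bigwedge^r\Hom_H(\cO^\times_{M,S,T},\Z[H])$. We assume it for all such data. In this section $u=u^{TN}$, and $u(\chi)$ means $u(\ind_{G_K}^G\chi)$ for a linear character $\chi$ of $G_K$.

\subsection{Fitting ideals and power series}

\begin{lem}\label{fitt}
Let $\Sigma$ be a non-empty finite set of finite places containing those ramified in $M/K$. Then $u_H\Fitt_{\Z_p[H]}(X_\Sigma(M))\subseteq\Z_p[H]$.
\end{lem}

\begin{proof}
Work in the local factor $R$ of $\Z_p[H]$ attached to a character $\theta$ of the prime-to-$p$ part of $H$. Replacing $M$ by a subfield, we may assume that $\theta$ is faithful. Then the archimedean places which do not split completely contribute nothing to $R\otimes Y_S$. Let $V$ consist of the other archimedean places, together with enough completely split finite places outside $\Sigma\cup T$ to generate the $T$-ray class group of $M$. Let $S=S_\infty\cup\Sigma\cup V$.

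Over $R$, the $T$-modified complex is then an endomorphism of some $R^n$ with cokernel $R\otimes X_S$. Choose the basis so that the first $r$ coordinates induce the projection to $R\otimes Y_V$. The endomorphism becomes $(0,\dots,0,\phi_{r+1},\dots,\phi_n)$, and the matrix of the $\phi_i$ presents $R\otimes X_\Sigma$.

By the definition of $\Omega(M/K)$, the zeta element is $u_H$ times a generator of the determinant of the complex. So, up to a unit of $R$, the element $\epsilon$ equals $u_H\cdot(\phi_{r+1}\wedge\dots\wedge\phi_n)$ applied to a generator of $\bigwedge^nR^n$ \cite[\S5 and the proof of theorem 7.5]{BKS16}. Evaluating wedges of $r$ coordinate functionals on $\epsilon$ gives $u_H$ times each maximal minor. These values lie in $R$ by assumption.
\end{proof}

For a linear character $\chi$ of $G_K$, let $s(\chi)$ be the number of $p$-adic places at which $\chi$ is locally trivial.

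\begin{prop}\label{abmc}
Let $\cG=\Gal(MK_\infty/K)$. There is a $v\in\Lambda(\cG)^\times$ such that $\chi(v)=u(\chi)$ for all characters $\chi$ of $\cG$ with $s(\chi)=0$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the set of finite places ramified in $MK_\infty$. The module $X_\Sigma(MK_\infty)$ is finitely generated over $\Z_p$ and surjects onto its analogue at each finite layer. By lemma \ref{fitt}, for every $d$ in its Fitting ideal, $\chi\mapsto\chi(d)u(\chi)$ is given by an element of $\Lambda(\cG)$. We may take $d$ to be a power of $\gamma-1$, where $\gamma$ generates a small open subgroup isomorphic to $\Z_p$. So $u$ agrees at almost all characters with some $v\in\Lambda(\cG)[1/(\gamma-1)]$.

Fix a generator $\gamma_K$ of $\Gamma_K$. For each $\chi$, the element $v$ yields a quotient of power series $v_\chi(X)$, characterised by $v_\chi(\rho(\gamma_K)-1)=u(\chi\rho)$ for almost all characters $\rho$ of $\Gamma_K$. To study it, we may take $M$ to be the field cut out by $\chi$. Then $\chi$ is ramified at all non-$p$-adic places of $\Sigma$. So $Y_\Sigma(MK_\infty)$ has length $s(\chi)$ over the discrete valuation ring obtained by localising $\Lambda(\cG)$ at $\chi$. Hence
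\begin{equation}\label{pole}
\operatorname{ord}_{X=0}v_\chi\ge-s(\chi),\qquad\text{and}\qquad v_\chi(0)=u(\chi)\ \text{ if }s(\chi)=0.
\end{equation}

Suppose $v_\chi$ has a pole of order $j\ge1$ at $0$. Given $N$, choose $\tau\colon G_K\to\Delta=\Z/p^N$ such that
\begin{equation}\label{tau}
\begin{gathered}
\text{$\tau$ is unramified and surjective at each $p$-adic place where $\chi$ is locally trivial,}\\
\text{and $\tau$ is locally trivial at the other $p$-adic places.}
\end{gathered}
\end{equation}
Then $s(\chi\delta)=0$ for every non-trivial character $\delta$ of $\Delta$. The $v_{\chi\delta}$ are the specialisations of a single element $\tilde v$ of $\Z_p[\chi][\Delta][[X]][1/D]$, where $D\in\Z_p[X]$ is a distinguished polynomial.

Let $s$ be the number of $p$-adic places. Choose $m$ such that $\chi\rho$ is ramified at all of them unless $\rho^{p^m}=1$. Neither number depends on $N$. By \eqref{pole}, applied to the characters $\chi\delta\rho$, no specialisation of
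\[
X^j\Big(\frac{(1+X)^{p^m}-1}{X}\Big)^s\,\tilde v
\]
has a pole. By Weierstrass division, this element lies in $\Z_p[\chi][\Delta][[X]]$. Its constant term vanishes at all $\delta\neq1$, so it is a multiple of $\sum_{a\in\Delta}a$. Its value at $\delta=1$ is therefore divisible by $p^N$. But that value is $p^{ms}(X^jv_\chi)(0)$, which is non-zero and independent of $N$. This contradiction shows that there are no poles.

Thus $v\in\Lambda(\cG)[1/p]\cap\Lambda(\cG)[1/(\gamma-1)]=\Lambda(\cG)$. By the class number formula, the product of the $u(\chi)$ over all characters of any finite layer is a unit. Compare two consecutive high layers. The values $u(\chi)=\chi(v)$ at the new characters are integral and have unit product, so each is a unit. Every maximal ideal of $\Lambda(\cG)$ arises from such a character, and hence $v$ is a unit.
\end{proof}

\subsection{Trivial zeros}

The next lemma lets us avoid the characters for which auxiliary primes are of no use. Its solvable case is an argument familiar from work on Dedekind's conjecture \cite{Uch75}.

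\begin{lem}\label{grp}
Let $H$ be a finite group and $H_0$ a normal subgroup with $H/H_0$ cyclic. Let $J\subseteq R(H)$ be spanned by the $\ind_U^H\chi$ with $\chi$ linear and non-trivial on $U\cap H_0$. Then $R(H)=J+R(H/H_0)$.
\end{lem}

\begin{proof}
Write $[U]$ for $\ind_U^H1$ modulo $J$. A linear character of $U$ which is trivial on $U\cap H_0$ extends to $H/H_0$, and $J$ is stable under twisting by characters of $H/H_0$. By Brauer's theorem it suffices to prove $[U]=[UH_0]$. We use induction on $|H|$. This allows us to assume that $U$ is a maximal subgroup with $UH_0=H$.

Suppose $H$ has an abelian minimal normal subgroup $B$. If $B\subseteq U$, apply the induction hypothesis to $H/B$. Otherwise $H=B\rtimes U$. Then $\ind_U^H1-1$ is a sum of characters $\ind_{BU_\lambda}^H\lambda$, where $\lambda\neq1$ is a character of $B$, extended trivially to its stabiliser $U_\lambda$. These lie in $J$ if $B\subseteq H_0$. If not, $B$ is central. Each $\lambda$ is then a non-trivial character of $H$ killing $U$, and so is non-trivial on $H_0$.

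Suppose there is no such $B$. Call a proper subgroup \emph{full} if it surjects onto $H/H_0$. By induction, $[V]=[V']$ for full subgroups $V\subseteq V'$. We claim that all full subgroups have the same class. This is clear if $H_0=H$.

Otherwise fix a prime $l$ dividing $[H:H_0]$, and let $H_l/H_0$ be the Sylow $l$-subgroup. Every full subgroup contains a cyclic full subgroup, which normalises a non-trivial $l$-subgroup $R$ of $H_l$. The normaliser $N_H(R)$ is proper by our assumption, hence full. If $R$ is not a Sylow subgroup of $H_l$, a Sylow $l$-subgroup $R'$ of $N_{H_l}(R)$ is strictly larger. By the Frattini argument $N_H(R)\cap N_H(R')$ is full, so $[N_H(R)]=[N_H(R')]$. Continuing, we reach the normaliser of a Sylow $l$-subgroup of $H_l$. This is unique up to conjugacy, which proves the claim.

By Solomon's induction theorem, $1=\sum m_j\ind_{E_j}^H1$ with $m_j\in\Z$ and $E_j$ solvable, hence proper. Taking $H_0$-invariants gives $1=\sum m_j\ind_{E_jH_0}^H1$. The transitive permutation characters of a cyclic group are linearly independent. So the $m_j$ with $E_j$ full add up to $1$, and the remaining terms of the second sum cancel. For those terms $[E_j]=[E_jH_0]$ by induction. The first sum therefore gives $[H]=[U]$.
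\end{proof}

\begin{proof}[Proof of theorem \ref{A}]
Regard each $v_\chi$ as a unit of the Iwasawa algebra of $\Gamma_\Q\supseteq\Gamma_K$. At almost all characters $\rho$ of $\Gamma_\Q$, it takes the value $u(\rho\cdot\ind_{G_K}^G\chi)$. So every additive relation among the $\ind\chi$ gives the corresponding multiplicative relation among the $v_\chi$. Hence $\ind\chi\mapsto v_\chi(0)$ defines a homomorphism $u^\natural$ on $R(G)$, which is abelian-integral by proposition \ref{abmc}. We show that $u=u^\natural$.

Apply lemma \ref{grp} to the groups $H=\Gal(L/\Q)$, with $H_0$ fixing $L\cap\Q(\mu_{p^\infty})$. A non-trivial Dirichlet character of $p$-power conductor has $s(\chi)=0$, and so is covered by \eqref{pole}. It remains to prove $u(\chi)=u^\natural(\chi)$ for linear characters $\chi$ of $G_K$ with $s(\chi)>0$ which are either trivial, or non-trivial on $G_{K(\mu_{p^\infty})}$.

Given $N$, use lemma \ref{aux} to construct $\tau\colon G_K\to\Delta=\Z/p^N$ satisfying \eqref{tau} and ramified only at auxiliary primes $q_i$. If $\chi=1$, use a single prime. Otherwise lift $\sigma$ to $G_{K(\mu_{p^N})}$ and write it as a product of at most two elements outside $\ker\chi$. By Chebotarev's theorem we can then use at most two primes, with $\chi$ unramified at $q_i$ and $\chi(q_i)\neq1$. Let $M$ be cut out by $\chi$ and $\tau$, with group $H$. Let $\Sigma$ consist of the $q_i$ and the finite places where $\chi$ ramifies.

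There is a $d\in\Fitt(X_\Sigma(M))$ such that $\chi(d)$ lies in a finite set of non-zero numbers independent of $N$. If $\chi=1$, the only place in $\Sigma$ is totally ramified, so $X_\Sigma(M)=0$ and we take $d=1$. Otherwise choose for each $v\in\Sigma$ an element $\sigma_v$ of its decomposition group with $\chi(\sigma_v)\neq1$. The module $X_\Sigma(M)$ is killed by $\prod_v(\sigma_v-1)$. It has $|\Sigma|+1$ generators, because $H$ has two. So we may take $d=\prod_v(\sigma_v-1)^{|\Sigma|+1}$.

By lemma \ref{fitt}, $d(u_H-u^\natural_H)\in\Z_p[H]$. Map this element to $\Z_p[\chi][\Delta]$ by $h\mapsto\chi(h)\tau(h)$. By \eqref{pole}, the image vanishes at every non-trivial character of $\Delta$. So $\chi(d)(u(\chi)-u^\natural(\chi))$ is divisible by $p^N$. Letting $N\to\infty$ gives $u(\chi)=u^\natural(\chi)$.

Thus $u^{TN}$ is abelian-integral, which is the abelian eTNC. Along an abelian tower $L_\infty/K$, the zeta elements of the layers are then compatible generators of the determinants of the corresponding complexes. Their limit satisfies the Main Conjecture of \cite{BKS17}, and this implies the eMC by \cite[\S4.1]{MG22}.
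\end{proof}

\begin{thebibliography}{DDP11}
\bibitem[BB25]{BB25} D. Bullach, D. Burns, \emph{On Euler systems and Nekov\'a\v r--Selmer complexes}, arXiv:2509.13894.
\bibitem[BBDS]{BBDS} D. Bullach, D. Burns, A. Daoud, S. Seo, \emph{Dirichlet $L$-series at $s=0$ and the scarcity of Euler systems}, arXiv:2111.14689.
\bibitem[BF01]{BF01} D. Burns, M. Flach, \emph{Tamagawa numbers for motives with (non-commutative) coefficients}, Doc. Math. 6 (2001).
\bibitem[BKS16]{BKS16} D. Burns, M. Kurihara, T. Sano, \emph{On zeta elements for $\mathbb G_m$}, Doc. Math. 21 (2016).
\bibitem[BKS17]{BKS17} D. Burns, M. Kurihara, T. Sano, \emph{On Iwasawa theory, zeta elements for $\mathbb G_m$, and the equivariant Tamagawa number conjecture}, Algebra Number Theory 11 (2017).
\bibitem[Bol98]{Bol98} R. Boltje, \emph{A general theory of canonical induction formulae}, J. Algebra 206 (1998).
\bibitem[BS22]{BS22} D. Burns, T. Sano, \emph{On non-commutative Iwasawa theory and derivatives of Euler systems}, arXiv:2211.00276.
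\bibitem[Bur01]{Bur01} D. Burns, \emph{Equivariant Tamagawa numbers and Galois module theory I}, Compositio Math. 129 (2001).
\bibitem[Bur07]{Bur07} D. Burns, \emph{Congruences between derivatives of abelian $L$-functions at $s=0$}, Invent. Math. 169 (2007).
\bibitem[DDP11]{DDP11} S. Dasgupta, H. Darmon, R. Pollack, \emph{Hilbert modular forms and the Gross--Stark conjecture}, Ann. of Math. 174 (2011).
\bibitem[Del73]{Del73} P. Deligne, \emph{Les constantes des \'equations fonctionnelles des fonctions $L$}, Lecture Notes in Math. 349, Springer, 1973.
\bibitem[DKS]{DKS} S. Dasgupta, M. Kakde, J. Silliman, \emph{On the minus part of the equivariant Tamagawa number conjecture for an abelian CM extension of a totally real field}, arXiv:2312.09849.
\bibitem[DR80]{DR80} P. Deligne, K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
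\bibitem[Jau98]{Jau98} J.-F. Jaulent, \emph{Th\'eorie $\ell$-adique globale du corps de classes}, J. Th\'eor. Nombres Bordeaux 10 (1998).
\bibitem[JN]{JN} H. Johnston, A. Nickel, \emph{An unconditional proof of the abelian equivariant Iwasawa main conjecture and applications}, arXiv:2010.03186.
\bibitem[Kak13]{Kak13} M. Kakde, \emph{The main conjecture of Iwasawa theory for totally real fields}, Invent. Math. 193 (2013).
\bibitem[MG22]{MG22} A. Mej\'ias Gil, \emph{A Main Conjecture in non-commutative Iwasawa theory}, doctoral dissertation, arXiv:2211.03406.
\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}, 2nd ed., Springer, 2008.
\bibitem[Oli88]{Oli88} R. Oliver, \emph{Whitehead groups of finite groups}, LMS Lecture Note Series 132, 1988.
\bibitem[Rub96]{Rub96} K. Rubin, \emph{A Stark conjecture ``over $\Z$'' for abelian $L$-functions with multiple zeros}, Ann. Inst. Fourier 46 (1996).
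\bibitem[RW10]{RW10} J. Ritter, A. Weiss, \emph{Congruences between abelian pseudomeasures, II}, arXiv:1001.2091.
\bibitem[RW11]{RW11} J. Ritter, A. Weiss, \emph{On the ``main conjecture'' of equivariant Iwasawa theory}, J. Amer. Math. Soc. 24 (2011).
\bibitem[Ser77]{Ser77} J.-P. Serre, \emph{Linear representations of finite groups}, Springer, 1977.
\bibitem[Tay84]{Tay84} M. J. Taylor, \emph{Classgroups of group rings}, LMS Lecture Note Series 91, 1984.
\bibitem[TW95]{TW95} R. Taylor, A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).
\bibitem[Uch75]{Uch75} K. Uchida, \emph{On Artin $L$-functions}, T\^ohoku Math. J. 27 (1975).
\end{thebibliography}

\end{document}
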